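\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tg}{\tilde g}
\newcommand{\tu}{\tilde u}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\contr}{contr}
\DeclareMathOperator{\Pf}{Pfaff}
\DeclareMathOperator{\Ric}{Ric}

\title{The Decomposition of Global Conformal Invariants:\\ A Short Proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Alexakis, conjectured by Deser and
Schwimmer, that a Riemannian scalar of weight $-n$ with conformally invariant
integral over closed $n$-manifolds is the sum of a local conformal invariant, a
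divergence and a multiple of the Pfaffian. In odd dimensions $d>n$ we use a
center of mass in the Fefferman--Graham ambient space to attach a local
conformal invariant to the given scalar. The decomposition follows by
continuation to $d=n$.

\medskip\noindent
\emph{Key words:} conformal geometry; global invariants; ambient metric;
Deser--Schwimmer conjecture.

\noindent
\emph{Mathematics Subject Classification:} 53C18; 53B20; 53A55.
\end{abstract}

\section{Introduction}

The purpose of this paper is to give a short proof of the conjecture of Deser
and Schwimmer~\cite{DS} on conformally invariant curvature integrals. The
conjecture was established by Alexakis in the monograph~\cite{Abook} together
with the papers \cite{AI,AII,AT1,AT2}. We use no result from those works.

A \emph{Riemannian scalar of weight $-n$} is a real linear combination of
complete metric contractions
\begin{equation}\label{contraction}
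\contr\big(\nabla^{(m_1)}R\otimes\dots\otimes\nabla^{(m_r)}R\big),
\qquad \sum_{i=1}^r(m_i+2)=n,
\end{equation}
of iterated covariant derivatives of the curvature tensor. A \emph{Riemannian
vector field of weight $-n+1$} is defined in the same way, with one index left
free and $\sum(m_i+2)=n-1$.

\begin{theorem}[Alexakis]\label{main}
Let $P(g)$ be a Riemannian scalar of weight $-n$ such that
\[
\int_{M^n}P\big(e^{2\phi}g\big)\,dV_{e^{2\phi}g}=\int_{M^n}P(g)\,dV_g
\]
for all closed Riemannian manifolds $(M^n,g)$ and all $\phi\in C^\infty(M^n)$.
Then in dimension $n$
\[
P(g)=W(g)+\dv T(g)+c\cdot\Pf(R_{ijkl}),
\]
where $W$ is a Riemannian scalar of weight $-n$ with
$W(e^{2\phi}g)=e^{-n\phi}W(g)$ for all $\phi$, $T$ is a Riemannian vector field
of weight $-n+1$, and $c$ is a constant.
\end{theorem}

{\bf Remark.} Beyond elementary Riemannian geometry, the proof quotes three
results: the Chern--Gauss--Bonnet formula, Weyl's description of natural
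tensors by contractions, and the existence and uniqueness of the ambient metric
in \emph{odd} dimensions. The last two are stated in Section~\ref{sec3}.

\medskip
{\bf Earlier work.} Gilkey~\cite{G75} determined the integrands whose integral
does not depend on the metric at all, and Branson, Gilkey and
Pohjanpelto~\cite{BGP} treated the locally conformally flat case. Alexakis's
proof of Theorem~\ref{main} occupies several hundred pages. It removes the terms
of $P$ with the fewest factors by subtracting divergences and invariants of the
ambient metric, and then repeats the process. That this is possible is deduced
from his super divergence formula and from algebraic propositions proved by a
multiple induction, with special cases handled in \cite{AT1,AT2}.

Boulanger, Fran\c{c}ois and Lazzarini~\cite{BFL}, following Boulanger's work on
Weyl anomalies~\cite{Bou}, gave a treatment by BRST descent equations which also
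covers Chern--Simons densities. It draws on earlier computations of the local
BRST cohomology of gravity, on a Weyl-covariant tensor calculus and on the
cohomology of $\mathfrak{gl}(n)$.

The proof below obtains $W$ from $P$ in a single step. It has no induction on
the terms of $P$ and no division into cases, and it uses neither cohomology nor
the classification of local conformal invariants \cite{BEG,FG}.

\medskip
{\bf Sources of the method.} Varying the dimension is an old idea in this
subject. It underlies the argument of Deser and Schwimmer and Branson's
definition of $Q$-curvature~\cite{Br}, and Alexakis also rewrites identities of
weight $-n$ in higher dimensions \cite[Section~3]{AI}. The count of indices by
which we justify such rewriting is Gilkey's~\cite{G73}. The ambient metric is
due to Fefferman and Graham~\cite{FG}, and the harmonic extension of densities
to Graham, Jenne, Mason and Sparling~\cite{GJMS}. Our sum of points of the
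ambient space is a homogeneous version of the Riemannian center of
mass~\cite{K}. The use of ambient geodesics and the dilation field in place of
the linear structure of Minkowski space appears in work of Parisini, Skenderis
and Withers~\cite{PSW}. Formula~\eqref{Us} was suggested by the conformal
operator product expansion in flat space~\cite{FGG}. To our knowledge, the
operation $E_g$ of Lemma~\ref{lemE} and its use for this problem are new.

\medskip
We now state three lemmas and derive Theorem~\ref{main} from them.

\medskip
{\bf Conventions.} For odd $n$ there are no contractions \eqref{contraction},
so we fix an even $n\ge2$. The letter $d$ denotes a second, variable dimension.
We write
\[
w=n-d,\qquad
\cO=\{\text{real rational functions of $d$ with no pole at $d=n$}\}.
\]
Contractions are formal expressions which can be evaluated in any dimension. In
this way $P(g)$ is defined on $d$-manifolds. We also allow factors
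$\nabla^{(m)}\phi$, where $\phi$ is a function, and, in partial contractions,
factors $g_{ij}$ with both indices free. A trace $g^{ij}g_{ij}$ is never part of
a contraction; it is written as $d$ and put in the coefficient. Hence a
contraction on a product $M\times\R^k$, with functions pulled back from $M$,
restricts to the same contraction on $M$. The \emph{order} of a contraction is
found by adding $m+2$ for each factor $\nabla^{(m)}R$ and $m$ for each factor
$\nabla^{(m)}\phi$.

\begin{definition}
A contraction is \emph{admissible} if its factors have the form $\nabla^{(m)}R$
or $\nabla^{(k)}\phi$ with $k\ge1$. A \emph{correction term} is a linear
combination, with coefficients polynomial in $d$, of admissible complete
contractions of order $n$, each with at least one factor $\nabla^{(k)}\phi$.
\end{definition}

The conformal transformation laws of $R_{ijkl}$ and $\nabla$ have the same form
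in all dimensions. They show that for each contraction $C$ as in
\eqref{contraction} there is one correction term which equals
\begin{equation}\label{change}
e^{n\phi}C\big(e^{2\phi}g\big)-C(g)
\end{equation}
in every dimension $d$.

\medskip
{\bf The setting and claims of the three lemmas.} The first lemma transfers the
hypothesis on $P$ to dimension $d$. What matters is the factor $w$ in front
of $G$.

\begin{lemma}\label{lemG}
Let $P$ be as in Theorem~\ref{main}. There are a correction term $G(g,\phi)$
and a linear combination $Y(g,\phi)$ of admissible vector fields, with
coefficients depending on $d$, such that in every dimension $d>n$
\begin{equation}\label{PG}
e^{d\phi}P\big(e^{2\phi}g\big)
=e^{-w\phi}P(g)+w\,e^{-w\phi}G+\dv\big(e^{-w\phi}Y\big).
\end{equation}
\end{lemma}

Put $\sigma=e^{-\phi}$. Every term of \eqref{PG} is then of the following kind.

\begin{definition}
A \emph{Lagrangian} on $M^d$ is an operator $\sigma\mapsto L(\sigma)$ on
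positive functions which is locally a finite sum of terms
\begin{equation}\label{monomial}
f\,\sigma^{w-s}(D_1\sigma)\cdots(D_s\sigma),\qquad s\ge0,
\end{equation}
where $f$ is a smooth function and the $D_j$ are linear differential operators.
\end{definition}

The second lemma replaces these nonlinear expressions in $\sigma$ by linear
expressions in a function $u$, which plays the role of $\sigma^w$.

\begin{lemma}\label{lemE}
Let $d>n$ be odd. On each Riemannian manifold $(M^d,g)$ one can assign to every
Lagrangian $L$, by a local construction, a linear differential operator
$u\mapsto E_g[L]u$ so that:
\begin{enumerate}
\item[\rm(a)] $E_g[L]$ is $C^\infty(M)$-linear in $L$, and $E_g[\sigma^w]u=u$;
\item[\rm(b)] $E_g[\partial_iL]u=\partial_i\big(E_g[L]u\big)$ in local
coordinates, where $(\partial_iL)(\sigma)=\partial_i(L(\sigma))$;
\item[\rm(c)] if $\hat g=\Omega^2g$ with $\Omega>0$, and
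$\hat L(\Omega\sigma)=L(\sigma)$ for all $\sigma$, then
$E_{\hat g}[\hat L](\Omega^wu)=E_g[L]u$.
\end{enumerate}
\end{lemma}

Properties (a) and (b) force
$E_g[\sigma^{w-1}\partial_i\sigma]u=w^{-1}\partial_iu$, so $E_g$ has a pole at
$d=n$. The third lemma says that, apart from a single term, the pole is simple
and its residue annihilates constants.

\begin{definition}
Consider a linear combination, with coefficients in $\cO$, of complete or
partial contractions of factors $\nabla^{(m)}R$ and exactly one factor
$\nabla^{(k)}u$. We call it \emph{negligible} if the terms with $k=0$ have
coefficients in $w\cO$.
\end{definition}

\begin{lemma}\label{lemPole}
For the operation $E_g$ constructed in the proof of Lemma~\ref{lemE} there are
linear differential operators $K_g$ with the following property. For every
correction term $G$ there are a number $\kappa\in\R$ and a negligible scalar
$N(g,u)$ of order $n$ such that, for all large odd $d$,
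\begin{equation}\label{pole}
w\,E_g\big[\sigma^wG(g,-\log\sigma)\big]u=\kappa\,K_gu+N(g,u).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}, assuming the lemmas]
Choose $G$, $Y$, $\kappa$, $N$ satisfying \eqref{PG} and \eqref{pole}. We first
show that if $\kappa=0$, then the theorem holds with $c=0$.

Let $d$ be large and odd. On any $(M^d,g)$ consider the Lagrangian
$L_g(\sigma)=\sigma^{-d}P(\sigma^{-2}g)$, which is the left side of \eqref{PG},
and set
\[
\Lambda_g(u)=\int_{M}E_g[L_g]u\;dV_g,\qquad u\in C_c^\infty(M).
\]
If $\hat g=\Omega^2g$, then $\Omega^dL_{\hat g}(\Omega\sigma)=L_g(\sigma)$ and
$dV_{\hat g}=\Omega^ddV_g$. So (a) and (c) give
\begin{equation}\label{Lambda}
\Lambda_{\hat g}(\Omega^wu)=\Lambda_g(u).
\end{equation}
Now apply $E_g$ to the right side of \eqref{PG}. By (a) and (b), the last term
becomes the divergence of the compactly supported vector field
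$E_g[\sigma^wY^i]u$. Therefore
\[
\Lambda_g(u)=\int_M\big(uP(g)+N(g,u)\big)\,dV_g .
\]
Integrate by parts until no derivative falls on $u$. The terms of $N$ in which
$u$ is differentiated give $u$ times a divergence, and the other terms have
coefficients in $w\cO$. Thus
\begin{equation}\label{Wd}
\Lambda_g(u)=\int_Mu\,W_d(g)\,dV_g,\qquad W_d=P-\dv T_d+wS_d,
\end{equation}
where $T_d$ and $S_d$ are $\cO$-linear combinations of Riemannian vector fields
of weight $-n+1$ and of Riemannian scalars of weight $-n$, respectively. Since
$u$ is arbitrary and $w+d=n$, equation \eqref{Lambda} says that
\begin{equation}\label{Winv}
e^{n\phi}W_d\big(e^{2\phi}g\big)-W_d(g)=0
\end{equation}
on all $d$-manifolds, for all large odd $d$.

By \eqref{change}, the left side of \eqref{Winv} has the form
$\sum_h r_h(d)\,C^h(g,\phi)$, with finitely many $r_h\in\cO$ and complete
contractions $C^h$. This expression is valid in each dimension at which the
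coefficients of $W_d$ are finite, including $d=n$. Fix $(M^n,g)$, $\phi$ and
$x\in M^n$, and apply \eqref{Winv} on $M^n\times\R^{d-n}$. The rational function
$\sum_h r_h(d)\,C^h(g,\phi)(x)$ vanishes for infinitely many $d$, and hence at
$d=n$. So $W_n$ is a local conformal invariant in dimension $n$, and
\eqref{Wd} at $d=n$ reads $P=W_n+\dv T_n$.

It remains to arrange that $\kappa=0$. The Pfaffian is a Riemannian scalar of
weight $-n$, and by the Chern--Gauss--Bonnet formula its integral is a fixed
nonzero multiple of $\chi(M^n)$. It therefore has its own data $G_0$, $Y_0$,
$\kappa_0$, $N_0$. If $\kappa_0$ were zero, the Pfaffian would be a local
conformal invariant plus a divergence. A local conformal invariant of weight
$-n$ vanishes on flat space, hence on the round sphere, and we would get
$\chi(S^n)=0$. Thus $\kappa_0\ne0$. Equations \eqref{PG} and \eqref{pole} are
linear in $(P,G,Y,\kappa,N)$, so the first part of the proof applies to
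$P-(\kappa/\kappa_0)\Pf(R_{ijkl})$.
\end{proof}

\section{Proof of Lemma \ref{lemG}}

We need the following form of Gilkey's observation:
\begin{equation}\label{stable}
\parbox{0.8\textwidth}{\emph{If a real linear combination of admissible complete
contractions of order $n$ vanishes identically in dimension $n$, then it
vanishes identically in every dimension $d>n$.}}
\end{equation}

\begin{proof}[Proof of \eqref{stable}]
Evaluate the linear combination at $0\in\R^d$ on metrics
$g_{ij}=\delta_{ij}+O(|x|^2)$. The result is an $O(d)$-invariant polynomial in
the independent variables $\partial^\alpha g_{ij}(0)$, $|\alpha|\ge2$, and
$\partial^\beta\phi(0)$, $|\beta|\ge1$. Each monomial contains $n$ derivatives.
Each variable has at most twice as many indices as derivatives, so a monomial
has at most $2n$ indices. By invariance under coordinate reflections, every
index value occurs an even number of times in a monomial with nonzero
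coefficient. Such a monomial therefore uses at most $n$ values.

If the polynomial is nonzero, then by invariance under permutations it contains
a monomial which uses only values from $\{1,\dots,n\}$. It then stays nonzero
when all variables with an index greater than $n$ are set to zero. But this
amounts to evaluating on products $M^n\times\R^{d-n}$, where it vanishes by
assumption.
\end{proof}

Let $I_d$ be the correction term $e^{n\phi}P(e^{2\phi}g)-P(g)$. Setting $d=n$ in
its coefficients gives a real linear combination $I_n$, which we may evaluate in
any dimension. Write $I_n=\sum_{s\ge1}I^s$, with $I^s$ homogeneous of degree $s$
in $\phi$. Applying the hypothesis to all multiples of $\phi$, we find
\begin{equation}\label{Is}
\int_{M^n}I^s(g,\phi)\,dV_g=0
\end{equation}
on closed $n$-manifolds.

The linearization of $I^s$ in a direction $\psi$ is a sum of terms
$H^{i_1\dots i_k}\nabla^{(k)}_{i_1\dots i_k}\psi$, with $k\ge1$ and $H$ built from
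admissible factors. Use the Leibniz rule to move all derivatives \emph{but one}
off $\psi$. This gives an identity, valid in all dimensions,
\begin{equation}\label{lin}
\frac{\partial}{\partial\lambda}\Big|_{\lambda=0}I^s(g,\phi+\lambda\psi)
=\dv A_s(g,\phi,\psi)+\langle J_s(g,\phi),\nabla\psi\rangle ,
\end{equation}
where $\phi$ and $\psi$ occur in $A_s$ and $J_s$ only through their derivatives.
By \eqref{Is}, $\int\psi\,\dv J_s\,dV_g=0$ for all $\psi$ on closed
$n$-manifolds. Every finite jet of $(g,\phi)$ occurs on such a manifold, so
$\dv J_s$ vanishes identically in dimension $n$. It has order $n$, and by
\eqref{stable} it vanishes in all dimensions $d>n$.

Set $\psi=\phi$ in \eqref{lin}, divide by $s$ and sum over $s$. We obtain linear
combinations $A$ and $J$ of admissible vector fields such that, in all
dimensions $d>n$,
\[
I_n=\dv A+\langle J,\nabla\phi\rangle,\qquad \dv J=0 .
\]
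It follows that
\[
e^{-w\phi}I_n=\dv\big(e^{-w\phi}(A-w^{-1}J)\big)
+w\,e^{-w\phi}\langle A,\nabla\phi\rangle .
\]
The left side of \eqref{PG} equals $e^{-w\phi}(P+I_d)$, and the coefficients of
$I_d-I_n$ are polynomials divisible by $w$. Hence \eqref{PG} holds with
\[
G=\langle A,\nabla\phi\rangle+w^{-1}(I_d-I_n),\qquad Y=A-w^{-1}J .
\]
This proves Lemma~\ref{lemG}.\qed

\section{The proof of Lemmas \ref{lemE} and \ref{lemPole}}\label{sec3}

\subsection{The proof of Lemma \ref{lemE}}

{\bf Brief discussion.} The term \eqref{monomial} is obtained by differentiating
the product
\begin{equation}\label{product}
\sigma(x_0)^{w-s}\sigma(x_1)\cdots\sigma(x_s)
\end{equation}
in $x_1,\dots,x_s$ and restricting to the diagonal. We therefore look for a
substitute for \eqref{product} which is linear in $u$. In the flat model the
points $x_j$ are null vectors $X_j$ in Minkowski space. If $\sigma$ is a linear
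function there and $\tu=\sigma^w$, then \eqref{product} is a constant multiple
of the coefficient of $\tau_1\cdots\tau_s$ in
$\tu(X_0+\tau_1X_1+\dots+\tau_sX_s)$. This coefficient is linear in $\tu$. To
imitate it on a curved manifold, we extend $u$ to the ambient space and define
sums of nearby points of that space.

\medskip
{\bf The ambient metric.} Given smooth families of metrics $g_\rho$ and of
functions $u_\rho$ on $M^d$, with Taylor series $\sum_{b\ge0}g_b\rho^b$ and
$\sum_{b\ge0}u_b\rho^b$, where $g_0=g$ and $u_0=u$, put
\begin{equation}\label{ambient}
\tg=2\rho\,dt^2+2t\,dt\,d\rho+t^2g_\rho,\qquad \tu=t^wu_\rho .
\end{equation}
These are defined near $\{\rho=0\}$ in $\R_+\times M\times\R$. For a point
$X=(t,x,\rho)$ we write $\lambda X=(\lambda t,x,\rho)$. These dilations are
homotheties of $\tg$, with generator $\Xi=t\partial_t$. Since
$\mathcal L_\Xi\tg=2\tg$ and the one-form $\tg(\Xi,\cdot)=d(t^2\rho)$ is closed,
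\begin{equation}\label{straight}
\tilde\nabla\Xi=\mathrm{Id}.
\end{equation}

We quote the following from \cite[Theorem~2.3 and Chapter~3]{FG}.
\emph{Let $d\ge3$ be odd. For each $g$ one can choose $g_\rho$ so that
$\Ric(\tg)$ vanishes to infinite order at $\rho=0$. If $\tg$ and $\tg^*$ are
such metrics for $g$ and for $\Omega^2g$, then there is a diffeomorphism $\Psi$
between dilation-invariant neighborhoods of $\{\rho=0\}$, commuting with
dilations, such that $\Psi(t,x,0)=(\Omega(x)t,x,0)$ and $\Psi^*\tg-\tg^*$
vanishes to infinite order at $\rho=0$.}

We choose $g_\rho$ in this way. Write $'$ for $\partial_\rho$ and
$\theta=\frac12\tr_{g_\rho}g'_\rho$. The coordinate formula for the Laplacian
$\Delta=\nabla^i\nabla_i$ gives, as in \cite{GJMS},
\[
t^{2-w}\Delta_{\tg}\tu=-2\rho u_\rho''+(2w+d-2)u'_\rho
+\Delta_{g_\rho}u_\rho+\theta\,(wu_\rho-2\rho u'_\rho).
\]
As $d=n-w$, this vanishes to infinite order at $\rho=0$ exactly when, for all
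$b\ge1$,
\begin{equation}\label{urec}
b\,(n-2b+w)\,u_b=-\Big\{\text{coefficient of $\rho^{b-1}$ in }\
\Delta_{g_\rho}u_\rho+\theta\,(wu_\rho-2\rho u'_\rho)\Big\}.
\end{equation}
The right side involves only $u_0,\dots,u_{b-1}$, and $n-2b+w$ is odd, hence
nonzero. So \eqref{urec} determines each $u_b$ as a linear differential operator
applied to $u$. We choose $u_\rho$ with this Taylor series.

\medskip
{\bf Sums of points.} For nearby points $X$, $Z$ of the ambient space define the
tangent vector at $Z$
\[
V_X(Z)=\Xi_Z+\exp_Z^{-1}X .
\]
In Minkowski space this is just the vector $X$. We claim that, for $\lambda$
near $1$,
\begin{equation}\label{Vhom}
V_{\lambda X}(Z)=\lambda\,V_X(Z).
\end{equation}

\begin{proof}[Proof of \eqref{Vhom}]
Let $v=\exp_Z^{-1}X$ and $\gamma(r)=\exp_Z(rv)$. The flow of $\Xi$ preserves
geodesics, so $\Xi$ is a Jacobi field along $\gamma$. By \eqref{straight} its
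first covariant derivative is $\dot\gamma$ and its second is zero. Hence
$\tilde R(\Xi,\dot\gamma)\dot\gamma=0$. The field $\Xi+(1-r)\dot\gamma$ is thus
parallel and annihilated by $\tilde R(\cdot,\dot\gamma)\dot\gamma$, so
$r\big(\Xi+(1-r)\dot\gamma\big)$ is a Jacobi field. It vanishes at $r=0$, has
derivative $V_X(Z)$ there, and equals $\Xi_X$ at $r=1$. This means that the
differential of $\exp_Z$ at $v$ sends $V_X(Z)$ to $\Xi_X$. Equivalently, the
derivative of $X\mapsto V_X(Z)$ along $\Xi$ is $V_X(Z)$, which
gives~\eqref{Vhom}.
\end{proof}

Let $X_0,\dots,X_s$ be near a point $X_*$, and let $\tau=(\tau_0,\dots,\tau_s)$
be near $\tau_*=(1,0,\dots,0)$. We define the sum $Z=Z(\tau;X_0,\dots,X_s)$ as
the solution near $X_*$ of
\begin{equation}\label{sum}
\sum_{j=0}^s\tau_jV_{X_j}(Z)=\Xi_Z .
\end{equation}
For $\tau=\tau_*$ and $X_0=X_*$ the equation is $\exp_Z^{-1}X_*=0$, whose left
side has derivative $-\mathrm{Id}$ at $Z=X_*$. By the implicit function theorem,
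$Z$ is locally unique and smooth. Uniqueness gives the following rules.
\begin{enumerate}
\item[(i)] $Z$ is symmetric in the pairs $(\tau_j,X_j)$, $j\ge1$. Such a pair
can be omitted if $\tau_j=0$. If $X_j=X_0$, it can be omitted after adding
$\tau_j$ to $\tau_0$.
\item[(ii)] For $\lambda$ near $1$, a pair $(\tau_j,\lambda X_j)$ can be
replaced by $(\lambda\tau_j,X_j)$. This follows from \eqref{Vhom}.
\item[(iii)] $Z(\tau;\lambda X_0,\dots,\lambda X_s)=\lambda Z(\tau;X_0,\dots,X_s)$
for all $\lambda>0$, since dilations preserve $\tilde\nabla$ and $\Xi$.
\end{enumerate}

{\bf The substitute for \eqref{product}.} For nearby points
$x_0,\dots,x_s\in M$ let $X_j=(1,x_j,0)$. Write $[w]_s=w(w-1)\cdots(w-s+1)$,
which is nonzero since $w<0$, and define
\begin{gather}
U(\tau;x_0,\dots,x_s)=\tu\big(Z(\tau;X_0,\dots,X_s)\big),\nonumber\\
U_s(x_0;x_1,\dots,x_s)=\frac1{[w]_s}\,
\frac{\partial^sU}{\partial\tau_1\cdots\partial\tau_s}\Big|_{\tau=\tau_*}.
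\label{Us}
\end{gather}
Then $U_0=u$, and $U_s$ is symmetric in $x_1,\dots,x_s$. Each Taylor coefficient
of $U$ at $(\tau_*;x,\dots,x)$ depends only on finite jets of $\tg$ and $\tu$ at
$(1,x,0)$, and is linear in $\tu$.

We claim that $U_s$ shares three properties with \eqref{product}:
\begin{gather}
U_{s+1}(x_0;x_1,\dots,x_s,x_0)=U_s(x_0;x_1,\dots,x_s),\label{U1}\\
(w-s)\,\frac{\partial}{\partial y^i}U_{s+1}(x_0;x_1,\dots,x_s,y)\Big|_{y=x_0}
=\frac{\partial}{\partial x_0^i}U_s(x_0;x_1,\dots,x_s),\label{U2}\\
\hat U_s=\Omega(x_0)^{w-s}\,\Omega(x_1)\cdots\Omega(x_s)\,U_s .\label{U3}
\end{gather}
In \eqref{U3}, $\hat U_s$ is formed from $\hat g=\Omega^2g$ and
$\hat u=\Omega^wu$, and equality is meant to infinite order along the diagonal.

\begin{proof}[Proof of \eqref{U1}, \eqref{U2}, \eqref{U3}]
By (ii) and (iii), $U$ is homogeneous of degree $w$ in $\tau$. So
$\partial_{\tau_1}\cdots\partial_{\tau_s}U=\tau_0^{w-s}[w]_sU_s$ at
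$\tau=(\tau_0,0,\dots,0)$. By (i), adjoining the pair $(\tau_{s+1},X_0)$
replaces $\tau_0$ by $\tau_0+\tau_{s+1}$. Differentiating in $\tau_{s+1}$ gives
\eqref{U1}, because $[w]_{s+1}=(w-s)[w]_s$.

Next take $s+2$ points, with $x_{s+1}=y$. At $y=x_0$ the vector
$\tau_0\,\partial/\partial y^i-\tau_{s+1}\,\partial/\partial x_0^i$ annihilates
the left side of \eqref{sum} for each fixed $Z$. By implicit differentiation it
annihilates the solution $Z$, and so
\[
\tau_0\frac{\partial U}{\partial y^i}
=\tau_{s+1}\frac{\partial U}{\partial x_0^i}\qquad\text{at }y=x_0 .
\]
Applying $\partial_{\tau_1}\cdots\partial_{\tau_{s+1}}$ at $\tau_*$ gives
\eqref{U2}.

Finally, $\Psi^*\tu$ is homogeneous of degree $w$, equals $t^w\hat u$ at
$\rho=0$, and is $\tg^*$-harmonic to infinite order. By \eqref{urec} it agrees
to infinite order with the extension of $\hat u$. Put $\Omega_j=\Omega(x_j)$.
Since $\Psi$ preserves $\Xi$ and sends $X_j$ to $\Omega_jX_j$, we have, to
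infinite order at the points $(\tau_*;x,\dots,x)$,
\[
\hat U(\tau;x_0,\dots,x_s)
=\tu\big(Z(\tau;\Omega_0X_0,\dots,\Omega_sX_s)\big)
=\Omega_0^w\,U\Big(\tau_0,\frac{\Omega_1}{\Omega_0}\tau_1,\dots,
\frac{\Omega_s}{\Omega_0}\tau_s;x_0,\dots,x_s\Big).
\]
The last step uses (iii) and then (ii). Differentiating in
$\tau_1,\dots,\tau_s$ gives \eqref{U3}.
\end{proof}

{\bf The operation $E_g$.} For $L$ of the form \eqref{monomial} we set
\begin{equation}\label{defE}
\big(E_g[L]u\big)(x)
=f(x)\,\big(D_1\cdots D_sU_s\big)(x;x,\dots,x),
\end{equation}
where $D_j$ acts on the variable $x_j$, and we extend additively.

To see that this is well defined, expand each $D_j$ in coordinate derivatives.
By \eqref{U1} and the symmetry of $U_s$, the right side of \eqref{defE} does not
change when the factors $D_j\sigma$ are reordered, or when an undifferentiated
factor $\sigma$ is absorbed into the power of $\sigma$. These steps reduce $L$
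to a $C^\infty$-linear combination of the monomials
$\sigma^{w-s}\partial^{\alpha_1}\sigma\cdots\partial^{\alpha_s}\sigma$ with all
$|\alpha_j|\ge1$, and that combination is uniquely determined by $L$.

Property (a) is immediate. For (b), differentiate \eqref{defE} in $x^i$. The
derivatives falling on $f$ and on the variables $x_1,\dots,x_s$ correspond to
the terms of $\partial_iL$ in which $f$ or some $D_j\sigma$ is differentiated.
By \eqref{U2}, the derivative falling on $x_0$ corresponds to the remaining term
$(w-s)f\sigma^{w-s-1}(D_1\sigma)\cdots(D_s\sigma)\,\partial_i\sigma$. For (c),
note that $\hat L$ is obtained from \eqref{monomial} by replacing $f$ by
$\Omega^{s-w}f$ and $D_j$ by $D_j\circ\Omega^{-1}$. These factors cancel those
in \eqref{U3}. This proves Lemma~\ref{lemE}.\qed

\subsection{The proof of Lemma \ref{lemPole}}

We will show that the lemma holds with $K_gu=u_{n/2}$.

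The Lagrangian $\sigma^wG(g,-\log\sigma)$ is a linear combination, with
coefficients polynomial in $d$, of terms
\[
\sigma^{w-s}\contr\big(\nabla^{(m_1)}R\otimes\dots\otimes\nabla^{(m_r)}R\otimes
\nabla^{(k_1)}\sigma\otimes\dots\otimes\nabla^{(k_s)}\sigma\big)
\]
of order $n$ with $s\ge1$. By \eqref{defE}, the operation $wE_g$ replaces
$\sigma^{w-s}\nabla^{(k_1)}\sigma\otimes\dots\otimes\nabla^{(k_s)}\sigma$ by
\begin{equation}\label{B}
\frac{w}{[w]_s}\,B,\qquad
B=\nabla^{(k_1)}_{x_1}\cdots\nabla^{(k_s)}_{x_s}\,
\partial_{\tau_1}\cdots\partial_{\tau_s}U\,\Big|_{(\tau_*;x,\dots,x)} .
\end{equation}
Here $w/[w]_s\in\cO$, because $[w]_s$ has a simple zero at $w=0$. We first
express the tensor $B$ through the Taylor coefficients $g_b$ and $u_b$, and then
locate the poles of those coefficients.

\medskip
{\bf The form of $B$.} The definition of $B$ makes sense for \emph{arbitrary}
families $g_\rho$, $u_\rho$ in \eqref{ambient}, in any dimension, and with $w$
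an independent real parameter. Give $\nabla^{(m)}g_b$ ($b\ge1$) and
$\nabla^{(m)}u_b$ ($b\ge0$) the order $m+2b$, and let $k=k_1+\dots+k_s$. We
claim:
\begin{equation}\label{form}
\parbox{0.8\textwidth}{\emph{$B$ is given in all dimensions by one linear
combination, with coefficients polynomial in $w$, of partial contractions of
order $k$ in factors $g$, $\nabla^{(m)}R$, $\nabla^{(m)}g_b$ and exactly one
factor $\nabla^{(m)}u_b$. The terms in which this last factor is $u_0$ itself
have coefficients divisible by $w$.}}
\end{equation}

We use Weyl's theorem in its usual geometric form \cite{W,ABP}. \emph{Suppose
that the components of a tensor at the origin of any normal coordinate system
are fixed polynomials in the Taylor coefficients of $g$ and of some auxiliary
tensor fields. Then the tensor is a linear combination of partial contractions
of $g$ and of iterated covariant derivatives of $R$ and of the auxiliary
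fields.}

\begin{proof}[Proof of \eqref{form}]
First fix the dimension, and take normal coordinates for $g$ at $x$. At
$(1,x,0)$ we have $\tg=2\,dt\,d\rho+\sum(dx^i)^2$. Hence the Taylor coefficients
of $\tg^{-1}$, of the Christoffel symbols and of $\exp$ are polynomials in the
Taylor coefficients of $g_\rho$. The same holds for $\exp^{-1}$ and for $Z$,
since the linear maps inverted in constructing them are $\pm\mathrm{Id}$. By the
chain rule, each component of $B$ is a sum of such polynomials multiplied by
\[
\partial_t^j\partial_x^\alpha\partial_\rho^b\,\tu(1,x,0)
=[w]_j\,b!\,\partial^\alpha u_b(x),\qquad 1\le j+|\alpha|+b\le s+k .
\]
The lower bound holds because $s\ge1$. Thus $B$ is linear in $u_\rho$ and
polynomial in $w$ of degree at most $s+k$, and at $w=0$ it does not involve the
value $u_0(x)$. Weyl's theorem, applied to the coefficient of each power of $w$,
gives a formula of the asserted kind in this dimension, except for the statement
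about the order.

To find the order, pull back $\tg$ and $\lambda^{-w}\tu$ by the map
$(t,x,\rho)\mapsto(\lambda t,x,\lambda^{-2}\rho)$. This preserves the form
\eqref{ambient} and replaces $(g_b,u_b)$ by
$(\lambda^{2-2b}g_b,\lambda^{-2b}u_b)$ for all $b\ge0$. By (iii) it leaves $U$,
and hence $B$, unchanged. It multiplies a contraction of order $k'$ with $k$
free lower indices by $\lambda^{k-k'}$. So the terms with $k'\ne k$ sum to zero
and can be dropped.

Finally, replace $(M,g_\rho,u_\rho)$ by $(M\times\R,\,g_\rho+dz^2,\,u_\rho)$.
The old ambient space is the fixed set of the isometry $z\mapsto-z$ of the new
one, so it is totally geodesic. Hence the new $Z$, $U$ and $B$ restrict to the
old ones, and a formula valid in dimension $d+1$ is valid in dimension $d$. The
formal expressions of the asserted kind, of degree at most $s+k$ in $w$, form a
finite-dimensional vector space. Those which equal $B$ in dimension $d$ form a
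nonempty affine subspace, and these subspaces decrease with $d$. They therefore
have a common element.
\end{proof}

{\bf The poles of $g_b$ and $u_b$.} We return to $w=n-d$, with $d$ large and
odd, and to the families $g_\rho$, $u_\rho$ used to define $E_g$. The components
of $\Ric(\tg)$ tangent to $M$ are \cite[Chapter~3]{FG}
\[
\rho\,g_\rho''-\rho\,g'_\rho\,g_\rho^{-1}g'_\rho+\rho\,\theta\,g'_\rho
-\Big(\frac d2-1\Big)g'_\rho-\theta\,g_\rho+\Ric(g_\rho).
\]
The vanishing of the coefficient of $\rho^{b-1}$, and of its trace, gives
\[
b\Big(b-\frac d2\Big)g_b-\frac b2(\tr_gg_b)\,g=F_b,\qquad
b\,(b-d)\tr_gg_b=\tr_gF_b .
\]
Here $F_b$ is a linear combination, independent of $d$, of partial contractions
of order $2b$ in $g$, $R$ and $\nabla^{(m)}g_1,\dots,\nabla^{(m)}g_{b-1}$. At
$d=n$ the number $b-d$ is nonzero for $b\le n/2$, and $b-d/2$ is nonzero for
$b<n/2$. By induction on $b$,
\begin{equation}\label{greg}
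g_1,\ \dots,\ g_{n/2-1}\quad\text{and}\quad\tr_gg_{n/2}
\end{equation}
are $\cO$-linear combinations of contractions of $g$ and the $\nabla^{(m)}R$, of
the orders assigned to them above.

Now consider \eqref{urec} for $1\le b\le n/2$. Its right side has order $2b$ and
depends on $g_\rho$ only through $g$ and the quantities \eqref{greg}. In it,
$u_0$ is always either differentiated or multiplied by $w$. Negligible
expressions remain negligible under covariant differentiation, under
contraction, and under multiplication by curvature expressions with coefficients
in $\cO$. The factor $n-2b+w$ on the left of \eqref{urec} is invertible in $\cO$
for $b<n/2$, and equals $w$ for $b=n/2$. By induction on $b$,
\begin{equation}\label{ureg}
u_1,\ \dots,\ u_{n/2-1}\quad\text{and}\quad w\,u_{n/2}\quad
\text{are negligible,}
\end{equation}
again of the assigned orders.

\medskip
{\bf Conclusion of the proof.} By \eqref{B} and \eqref{form}, the left side of
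\eqref{pole} is an $\cO$-linear combination of complete contractions of order
$n$ in factors $\nabla^{(m)}R$, $\nabla^{(m)}g_b$ and one factor
$\nabla^{(m)}u_b$. The terms containing $u_0$ undifferentiated have coefficients
in $w\cO$. Since the order is $n$, only indices $b\le n/2$ occur, and the only
contractions involving $b=n/2$ are
\[
u_0\tr_gg_{n/2}\qquad\text{and}\qquad u_{n/2}.
\]
By \eqref{greg} and \eqref{ureg}, every term is therefore negligible except
possibly the term $q(d)\,u_{n/2}$, where $q\in\cO$. Put $\kappa=q(n)$. Then
$q-\kappa\in w\cO$, so $(q-\kappa)u_{n/2}$ is negligible by \eqref{ureg}. This
proves Lemma~\ref{lemPole}, and completes the proof of Theorem~\ref{main}.\qed

\end{document}
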